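\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\lam}{\mathcal{L}}
\newcommand{\ann}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Uniqueness threshold for the $p$-Laplace system]{Vectorial measure data problems: the sharp threshold for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J92; 35J57; 35A02; 35R06; 35B27}
\keywords{$p$-Laplace system; Measure data; SOLA; Nonuniqueness; Laminate}

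\begin{document}

\begin{abstract}
We determine for which $m$ the Dirichlet problem for the $p$-Laplace system has, for every datum in $L^m$, only one solution obtained as a limit of approximations. For $1<p<n$ and $p\ne2$, this happens precisely when $m\ge m_*$, where $m_*=m_*(n,p)>1$ is explicit. In particular, uniqueness fails for measure data, and already for $L^1$ data, in both the singular and the degenerate case.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Dirichlet problem for the $p$-Laplace system
\begin{equation}\label{model}
-\dv A(Du)=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\qquad A(\xi)\coloneqq|\xi|^{p-2}\xi .
\end{equation}
The set $\Omega$ is a bounded domain of $\R^n$, $n\ge2$, and both $u$ and $\mu$ take values in $\R^N$. Our standing assumptions are
\begin{equation}\label{range}
N\ge2,\qquad 1<p<n,\qquad p\ne2 .
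\end{equation}
When $\mu\in W^{-1,p'}$, strict monotonicity gives exactly one weak solution in $W^{1,p}_0$. This covers $\mu\in L^m$ for $m\ge np/(np-n+p)$. For smaller $m$, and for measures, solutions have infinite energy in general. They are constructed by regularizing $\mu$ and passing to the limit, see Definition~\ref{def.sola}. We ask whether the limit is determined by $\mu$.

\subsection{Existence, potential estimates and uniqueness}
For scalar equations, the approximation scheme is due to Boccardo and Gallou\"et \cite{BG89,BG92}, and its limits are called SOLA (solutions obtained as limits of approximations). For $\mu\in L^1$ the limit does not depend on the approximation \cite{Da,BBGGPV}; for general measures we refer to \cite{DMOP}. Much of nonlinear potential theory is formulated for such solutions. Recent examples are the Calder\'on--Zygmund theorems in \cite{DKM} and the gradient potential estimates of Byun, Song and Youn \cite{BSY} for obstacle problems with $1<p\le2-1/n$. Scalar obstacle problems with $L^1$ data are again uniquely solvable \cite{SY}.

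For the system \eqref{model}, existence with measure data was proved by Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM1,DHM2}. Kuusi and Mingione \cite{KM18} then showed that, for $p>2-1/n$, vectorial SOLA obey the upper Wolff potential bound of Kilpel\"ainen and Mal\'y \cite{KM94}; see also \cite{CYZ}. These results parallel the scalar theory. The parts of that theory which rest on the maximum principle have been much harder to transfer, as is pointed out in \cite[Section 1.1]{BSY} for the lower potential bound.

Uniqueness is the most basic of those parts. Its scalar proof tests the difference of two equations with a truncation of the difference of the solutions, and for systems the resulting integrand has no sign. Uniqueness for vector measures is known in the linear case $p=2$, for $p>n$, and, under a mild condition on the domain, for $p=n$ \cite{DHM3}; see also \cite{GIS}. To our knowledge, the question has been open for every $p$ in \eqref{range}, even for $\mu\in L^1$. The pathological scalar solutions of Serrin \cite{Se} and of Colombo and Tione \cite{CT} do not decide it, because they are not SOLA.

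\subsection{Main results}
For $\ell>0$ let $T_\ell(y)\coloneqq\min\{1,\ell/|y|\}\,y$, $y\in\R^N$. If $T_\ell(u)\in W^{1,p}_0(\Omega;\R^N)$ for all $\ell>0$, then $Du$ denotes the measurable map which agrees with $D[T_\ell(u)]$ on $\{|u|<\ell\}$.

\begin{definition}\label{def.sola}
Let $\mu\in L^1(\Omega;\R^N)$. A measurable map $u:\Omega\to\R^N$, with $T_\ell(u)\in W^{1,p}_0$ for all $\ell>0$, is a SOLA to \eqref{model} if there are $\mu_k\in L^1\cap W^{-1,p'}$ with $\mu_k\to\mu$ in $L^1$ such that the weak solutions $u_k\in W^{1,p}_0$ with data $\mu_k$ satisfy $u_k\to u$ and $Du_k\to Du$ in measure.
\end{definition}

By \eqref{marcin} below, one then has $Du_k\to Du$ in $L^q$ for every $0<q<n(p-1)/(n-1)$, so a SOLA is a distributional solution. Strong convergence of the data is the usual requirement for $L^1$ data \cite{Da,DKM}. A SOLA in this sense is also a SOLA in the wider sense used for measures.

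The threshold is expressed through the numbers
\begin{equation}\label{def.m}
\vartheta\coloneqq\left(\frac{\sqrt{p-1}-1}{\sqrt{p-1}+1}\right)^{2}\in(0,1),\qquad
m_*\coloneqq\frac{n(p-1+\vartheta)}{n(p-1)+p\vartheta}.
\end{equation}
Note that $1<m_*<np/(np-n+p)$.

\subsubsection{Nonuniqueness}
Our main result answers the uniqueness question in the negative, in the whole range \eqref{range}.

\begin{theorem}\label{thm.non}
Assume \eqref{range}, let $\partial\Omega$ be smooth, and let $1\le m<m_*$. Then there are a point $x_0\in\Omega$ and a datum $\mu\in L^m(\Omega;\R^N)$, smooth in $\overline\Omega\setminus\{x_0\}$, for which \eqref{model} has a family $\{u^t\}_{|t|<t_0}$ of pairwise distinct SOLA. Moreover, for each $t$:
\begin{itemize}
\item $u^t$ is smooth, and $Du^t\ne0$, in $\overline\Omega\setminus\{x_0\}$;
\item the approximation in Definition~\ref{def.sola} can be chosen so that $\mu_k\in L^\infty$, $u_k=u^t$ outside balls shrinking to $x_0$, and
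\[
\mu_k\to\mu\ \text{ in }L^m,\qquad A(Du_k)\to A(Du^t)\ \text{ in }L^{\frac{nm}{n-m}} .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Uniqueness cannot be restored by an entropy or renormalization condition that is stable under approximation. Any class of solutions which contains the weak solutions with bounded data, and is closed under the above convergence, contains every $u^t$.
\end{remark}

\subsubsection{Uniqueness}
The exponent $m_*$ is optimal, and the endpoint lies on the side of uniqueness.

\begin{theorem}\label{thm.uni}
Assume \eqref{range} and let $\mu\in L^{m_*}(\Omega;\R^N)$. Then \eqref{model} has exactly one SOLA $u$. Whenever $\mu_k\in L^1\cap W^{-1,p'}$ and $\mu_k\to\mu$ in $L^1$, the corresponding weak solutions satisfy $u_k\to u$ and $Du_k\to Du$ in measure.
\end{theorem}

Theorem~\ref{thm.uni} is proved by testing with a map that grows like $|u_1-u_2|^\vartheta$. The algebra behind this choice is that of $L^q$-dissipativity and $q$-ellipticity for linear operators \cite{CM,CD}.

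For Theorem~\ref{thm.non}, we observe that linearizations of \eqref{model} have the same ``identity plus rank one'' form as De Giorgi's system with an unbounded solution \cite{DG}. We construct a self-similar map $u$ at which the linearized system has a solution of infinite energy that is less singular than $u$. The implicit function theorem then gives a curve of solutions with the same datum. The main difficulty is that the coefficients of the linearized system must be generated by a gradient. We overcome it, with no loss in the exponent, by means of laminates and the Murat--Tartar theory of $H$-convergence \cite{Ta}. The equivariant ansatz in Section~\ref{sec.model} is in the spirit of the linear examples in \cite{DG,Fr,Mo}.

The paper is arranged as follows. Section~\ref{sec.pre} collects notation and standard tools. Section~\ref{sec.comp} contains the comparison estimates needed for uniqueness. In Section~\ref{sec.ref} we construct a linear reference system with a suitable singular solution, and in Section~\ref{sec.lin} we replace it by a linearization of \eqref{model}. Both theorems are proved in Section~\ref{sec.proof}.

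\section{Preliminaries}\label{sec.pre}
\subsection{Notation}
The letter $c$ stands for positive constants that may change at each occurrence. We write $B_r$ for the ball of radius $r$ about the origin, $\ann\coloneqq B_2\setminus\overline B_1$, and $e_i$ for the coordinate vectors of both $\R^n$ and $\R^N$. Matrices in $\R^{N\times n}$ carry the Euclidean product $\xi:\eta$. A \emph{tensor} is a symmetric positive definite operator $\BB$ on $\R^{N\times n}$, and $\BB[\eta]\coloneqq\BB\eta:\eta$. We also set
\begin{equation}\label{kappa}
\kappa\coloneqq\frac{|p-2|}{p},\qquad\text{so that}\qquad \frac{1-\vartheta}{1+\vartheta}=\frac{2\sqrt{p-1}}{p}=\sqrt{1-\kappa^2}.
\end{equation}

\subsection{Basic properties of the vector field $A(\cdot)$}
For $\xi\ne0$, the derivative $\partial A(\xi)$ is the tensor
\begin{equation}\label{dA}
\partial A(\xi)[\eta]=|\xi|^{p-2}\left(|\eta|^2+(p-2)\frac{(\xi:\eta)^2}{|\xi|^2}\right),
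\end{equation}
whose eigenvalues are $\frac p2(1\pm\kappa)|\xi|^{p-2}$. Consequently,
\begin{equation}\label{mono}
(A(\xi_1)-A(\xi_2)):(\xi_1-\xi_2)\ge c^{-1}(|\xi_1|+|\xi_2|)^{p-2}|\xi_1-\xi_2|^2 .
\end{equation}

\begin{lemma}\label{lem.angle}
For all $\xi_1,\xi_2\in\R^{N\times n}$ and every unit vector $e\in\R^N$,
\[
(A(\xi_1)-A(\xi_2)):\big(I-(1-\vartheta)e\otimes e\big)(\xi_1-\xi_2)\ge0 .
\]
\end{lemma}
\begin{proof}
Let $\eta=\xi_1-\xi_2\neq0$. Integrating \eqref{dA} along the segment shows that the first factor is a positive multiple of $\eta+S\eta$, with $\|S\|\le\kappa$. By \eqref{kappa}, the second factor is a positive multiple of $\eta+S'\eta$, with $\|S'\|\le\sqrt{1-\kappa^2}$. Their angles with $\eta$ are at most $\arcsin\kappa$ and $\arcsin\sqrt{1-\kappa^2}$, and these add up to $\pi/2$.
\end{proof}

\subsection{$H$-convergence}
Let $U\subset\R^n$ be bounded and open, and let $\BB_j,\BB$ be measurable tensor fields on $U$ with common positive lower and upper bounds. Such common bounds are always understood when we speak of $H$-convergence. One says that $\BB_j$ $H$-converges to $\BB$ if, for every $F\in W^{-1,2}(U;\R^N)$, the solutions in $W^{1,2}_0$ of $-\dv(\BB_jDw_j)=F=-\dv(\BB Dw)$ satisfy $w_j\rightharpoonup w$ in $W^{1,2}$ and $\BB_jDw_j\rightharpoonup\BB Dw$ in $L^2$.

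We use the following classical facts, whose proofs are the same for equations and for systems of this type. See \cite{Ta} and \cite[Chapter 1]{Al}, and \cite{BD} for the equivalent vectorial $\Gamma$-convergence.
\begin{itemize}
\item[(H1)] The set of fields with given bounds is compact and metrizable for $H$-convergence.
\item[(H2)] If $\BB_j$ $H$-converges to $\BB$, $w_j\rightharpoonup w$ in $W^{1,2}$, and $\dv(\BB_jDw_j)$ is bounded in $L^2$, then $\BB_jDw_j\rightharpoonup\BB Dw$.
\item[(H3)] $H$-convergence passes to open subsets. Hence, by (H1), it holds on $U$ if it holds on finitely many open sets covering $U$ up to a null set.
\item[(H4)] If $\BB_j-\BB_j'\to0$ in measure, then the two sequences have the same $H$-limits. (This follows from the div-curl lemma and Meyers' higher integrability estimate.) In particular, convergence a.e.\ implies $H$-convergence.
\item[(H5)] Let $\TT_1,\TT_2$ be continuous tensor fields on $\overline U$, $\tau\in(0,1)$ and $\nu\in\R^n\setminus\{0\}$. Let $\BB_j=\TT_1$ where the fractional part of $jx\cdot\nu$ is less than $\tau$, and $\BB_j=\TT_2$ elsewhere. Then $\BB_j$ $H$-converges to the field $\TT$ given pointwise by
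\begin{equation}\label{lamination}
\TT[\eta]=\min_{y\in\R^N}\Big\{\tau\,\TT_1[\eta+(1-\tau)y\otimes\nu]+(1-\tau)\,\TT_2[\eta-\tau y\otimes\nu]\Big\}.
\end{equation}
\end{itemize}
In \eqref{lamination} one has $\TT\le\tau\TT_1+(1-\tau)\TT_2$. By the Cauchy--Schwarz inequality, the least eigenvalues satisfy
\begin{equation}\label{reuss}
\lambda_{\min}(\TT)^{-1}\le\tau\lambda_{\min}(\TT_1)^{-1}+(1-\tau)\lambda_{\min}(\TT_2)^{-1}.
\end{equation}

\section{Comparison estimates}\label{sec.comp}
In this section $u_k\in W^{1,p}_0$ denotes the weak solution of \eqref{model} with datum $\mu_k\in L^1\cap W^{-1,p'}$. Since $A(Du_k):D[T_\ell(u_k)]\ge0$ on $\{|u_k|\ge\ell\}$, testing with $T_\ell(u_k)$ gives
\begin{equation}\label{energy}
E_k(\ell)\coloneqq\int_{\{|u_k|<\ell\}}|Du_k|^p\,dx\le\int_\Omega|\mu_k|\min\{|u_k|,\ell\}\,dx .
\end{equation}
Suppose that $\{\mu_k\}$ is bounded in $L^1$. Then $E_k(\ell)\le c\ell$, and summation over the sets $\{2^i\ell\le|u_k|<2^{i+1}\ell\}$ gives $\int_\Omega|D[T_\ell(u_k)]|^p\,dx\le c\ell$. Sobolev's inequality and the bound $|\{|Du_k|>t\}|\le|\{|u_k|\ge\ell\}|+t^{-p}E_k(\ell)$ now yield, as in \cite{BBGGPV},
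\begin{equation}\label{marcin}
|\{|u_k|\ge t\}|\le ct^{-\frac{n(p-1)}{n-p}},\qquad|\{|Du_k|>t\}|\le ct^{-\frac{n(p-1)}{n-1}} .
\end{equation}

\begin{lemma}\label{lem.tail}
If $\mu_k\to\mu$ in $L^1$ and $\mu\in L^{m_*}$, then
\[
\lim_{\ell\to\infty}\limsup_{k\to\infty}\ell^{\vartheta-1}E_k(\ell)=0 .
\]
\end{lemma}
\begin{proof}
Let $v=\min\{|u_k|,\ell\}$. By \eqref{energy},
\[
\int_{\{v<t\}}|Dv|^p\,dx\le\int_\Omega|\mu_k|\min\{v,t\}\,dx\qquad\text{for }0<t\le\ell .
\]
Integration against the measure $(1-\vartheta)t^{\vartheta-2}dt+\ell^{\vartheta-1}\delta_\ell$ on $(0,\ell]$ gives
\[
\vartheta\int_{\{v>0\}}v^{\vartheta-1}|Dv|^p\,dx\le\int_\Omega|\mu_k|v^\vartheta\,dx .
\]
Put $q=n(p-1+\vartheta)/(n-p)$. By \eqref{def.m} we have $q=\vartheta m_*'$. Sobolev's inequality for $v^{(p-1+\vartheta)/p}$ and H\"older's inequality give
\[
\|v\|_{L^q}^{p-1+\vartheta}\le c\|\mu\|_{L^{m_*}}\|v\|_{L^q}^\vartheta+c\ell^\vartheta\|\mu_k-\mu\|_{L^1}.
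\]
Hence there is $c_0$, independent of $\ell$, such that $\|v\|_{L^q}\le c_0$ for all $k\ge k(\ell)$. For these $k$ and any $t>0$, we use \eqref{energy} and $\ell^{\vartheta-1}v\le v^\vartheta$ to obtain
\[
\ell^{\vartheta-1}E_k(\ell)\le\ell^\vartheta\|\mu_k-\mu\|_{L^1}+\ell^{\vartheta-1}t\|\mu\|_{L^1}+c_0^\vartheta\|\mu\|_{L^{m_*}(\{v>t\})}.
\]
Since $|\{v>t\}|\le(c_0/t)^q$, it remains to let $k$, $\ell$ and $t$ tend to infinity, in this order.
\end{proof}

\begin{lemma}\label{lem.comp}
For all $j,k$ and $\ell>0$, the difference $w=u_j-u_k$ satisfies
\[
\int_{\{|u_j|+|u_k|<\ell\}}\frac{(A(Du_j)-A(Du_k)):Dw}{(1+|w|)^{2-\vartheta}}\,dx\le c\ell^\vartheta\|\mu_j-\mu_k\|_{L^1}+c\ell^{\vartheta-1}\big(E_j(2\ell)+E_k(2\ell)\big)
\]
with $c=c(p)$.
\end{lemma}
\begin{proof}
Let $\Phi=(1+|w|)^{\vartheta-1}w$ and
\begin{equation}\label{cutoff}
h=\min\Big\{1,\Big(2-\frac{|u_j|+|u_k|}{\ell}\Big)_+\Big\}.
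\end{equation}
We test the difference of the two systems with $h\Phi\in W^{1,p}_0\cap L^\infty$. With $e=w/|w|$,
\[
D\Phi=(1+|w|)^{\vartheta-2}\Big(Dw+|w|\big(I-(1-\vartheta)e\otimes e\big)Dw\Big).
\]
By Lemma~\ref{lem.angle}, the term containing $hD\Phi$ dominates the left-hand side of the assertion. The other two terms are integrals over $\{|u_j|+|u_k|<2\ell\}$. There $|\Phi|\le(2\ell)^\vartheta$ and $|Dh|\le(|Du_j|+|Du_k|)/\ell$, which gives the right-hand side.
\end{proof}

\section{Singular solutions to reference problems}\label{sec.ref}
Fix $m\in[1,m_*)$. By \eqref{def.m} we can choose $\gamma$ with
\begin{equation}\label{gamma}
\frac{n-p}{p-1+\vartheta}<\gamma<\frac{n/m-p}{p-1},\qquad\text{and we set}\qquad\beta\coloneqq n-p-(p-2)\gamma .
\end{equation}
Then $\gamma<\beta<(1+\vartheta)\gamma$. In view of \eqref{kappa}, this gives
\begin{equation}\label{beta}
0<\frac\beta2\big(1+\sqrt{1-\kappa^2}\big)<\gamma,\qquad\text{and hence}\qquad-\frac{\beta^2\kappa^2}{4}<\gamma(\gamma-\beta).
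\end{equation}

\subsection{Self-similar coefficients}
Let $\mathcal M$ be the class of measurable tensor fields on $\R^n\setminus\{0\}$ which are bounded and uniformly positive on $\ann$ and satisfy
\[
\BB(2x)=2^{\beta+2-n}\BB(x).
\]
Such a field is determined by its restriction to $\ann$. If $u$ is smooth in $\R^n\setminus\{0\}$, $Du\ne0$ and $u(2x)=2^{-\gamma}u(x)$, then $\partial A(Du)\in\mathcal M$.

We call $z\in\mathbb C$ an \emph{exponent} of $\BB\in\mathcal M$ if there is a nonzero $w\in W^{1,2}_{\rm loc}(\R^n\setminus\{0\};\mathbb C^N)$ with
\begin{equation}\label{floquet}
\dv(\BB Dw)=0\quad\text{in }\R^n\setminus\{0\},\qquad w(2x)=2^{-z}w(x).
\end{equation}
We say that $\BB$ has \emph{property} (S) if it has an exponent $z$ with $\beta/2<\re z<\gamma$.

Exponents are handled by the usual Floquet method, cf.\ \cite{Ku}. Let $H^0$ and $H^1$ be the spaces of maps $v$ in $L^2_{\rm loc}$ and $W^{1,2}_{\rm loc}(\R^n\setminus\{0\};\mathbb C^N)$, respectively, with $v(2x)=v(x)$. They are normed by restriction to $\ann$, and $H^0$ is embedded in the antidual $(H^1)^*$ through $\int_\ann g\cdot\overline\phi\,|x|^{-n}dx$. Define $P(z):H^1\to(H^1)^*$ by
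\[
\langle P(z)v,\phi\rangle\coloneqq\int_\ann\BB D(|x|^{-z}v):D(|x|^{z-\beta}\overline\phi)\,dx .
\]
The integrand times $dx$ is invariant under $x\mapsto2x$. Summing over dyadic annuli, we see that for $g\in H^0$,
\begin{equation}\label{unfold}
P(z)v=g\quad\Longleftrightarrow\quad-\dv\big(\BB D(|x|^{-z}v)\big)=|x|^{\beta-n-z}g\ \text{ in }\R^n\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem.stable}
Let $\BB\in\mathcal M$.
\begin{itemize}
\item[(i)] $P(z)$ is invertible unless $z$ is an exponent. The exponents form a locally finite subset of $\mathbb C$, and their real parts form a locally finite subset of $\R$.
\item[(ii)] If $\BB$ has property {\rm(S)} and $\BB_j\in\mathcal M$ $H$-converges to $\BB$ on $\ann$, then $\BB_j$ has property {\rm(S)} for all large $j$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $z$ in a bounded set, $P(z)+\lambda$ is coercive when $\lambda$ is large, depending on $\BB$ only through its bounds. Since $H^1$ is compactly embedded in $H^0$, $P(z)$ is a holomorphic family of Fredholm operators of index zero. If $\re z=\beta/2$ and $w=|x|^{-z}v$, then $\langle P(z)v,v\rangle=\int_\ann\BB Dw:\overline{Dw}\,dx$. This vanishes only if $w$ is constant, and then $w=0$ because $|2^{-z}|\ne1$. The analytic Fredholm theorem shows that the set of exponents is locally finite. It is invariant under $z\mapsto z+2\pi i/\log2$, which gives the last assertion.

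(ii) Let $\mathcal D\subset\{\beta/2<\re z<\gamma\}$ be a closed disc centered at an exponent $z_0$ of $\BB$, with no exponent of $\BB$ on $\partial\mathcal D$. Fix $\lambda$ large and consider the compact operators
\[
\mathcal K(z)=\lambda(P(z)+\lambda)^{-1},\qquad\mathcal K_j(z)=\lambda(P_j(z)+\lambda)^{-1}
\]
on $H^0$, where $P_j$ corresponds to $\BB_j$. They are holomorphic near $\mathcal D$. The operator $I-\mathcal K(z)$ fails to be invertible exactly at the exponents of $\BB$, and likewise for $\BB_j$.

Let $z_j\to z$ in $\mathcal D$ and $g_j\rightharpoonup g$ in $H^0$. Then $v_j=\mathcal K_j(z_j)g_j$ is bounded in $H^1$, and
\[
-\dv\big(\BB_jD(|x|^{-z_j}v_j)\big)=\lambda|x|^{\beta-n-z_j}(g_j-v_j).
\]
By scaling and (H3), $\BB_j$ $H$-converges to $\BB$ on every annulus centered at the origin. So (H2) identifies each weak limit of $v_j$ as $\mathcal K(z)g$, and $v_j\to\mathcal K(z)g$ strongly in $H^0$. The same holds for $\mathcal K(z_j)g_j$. It follows that $\sup_{\mathcal D}\|\mathcal K_j-\mathcal K\|\to0$, so the inverses $(I-\mathcal K_j)^{-1}$ are uniformly bounded on $\partial\mathcal D$ for large $j$.

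If infinitely many $\BB_j$ had no exponent in $\mathcal D$, the maximum principle would bound $(I-\mathcal K_j(z_0))^{-1}$ along that subsequence. This is impossible, since $(I-\mathcal K_j(z_0))v\to0$ for any $v$ in the nontrivial kernel of $I-\mathcal K(z_0)$.
\end{proof}

\subsection{Laminates}
We define a \emph{laminate} $\lam$, together with its root, its skeleton $\Sigma(\lam)\subset\R^{N\times n}$ and its tensor $\TT(\lam)$, by finite recursion.
\begin{itemize}
\item A matrix $\xi\ne0$ is a laminate, called a leaf. Its root is $\xi$, its skeleton is $\{\xi\}$ and its tensor is $\partial A(\xi)$.
\item Let $\lam_1,\lam_2$ be laminates whose roots satisfy $\xi_1-\xi_2=a\otimes\nu\ne0$, and let $\tau\in(0,1)$. Joining them with weights $\tau$ and $1-\tau$ gives a laminate with root $\tau\xi_1+(1-\tau)\xi_2$ and skeleton $\Sigma(\lam_1)\cup\Sigma(\lam_2)\cup[\xi_1,\xi_2]$. Its tensor is given by \eqref{lamination} with $\TT_i=\TT(\lam_i)$.
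\end{itemize}
Adding a matrix $g$ to all the matrices in $\lam$ gives a laminate $g+\lam$, provided that no leaf becomes zero, and $\TT(g+\lam)$ is continuous in $g$. Multiplying all the matrices by $c\neq0$ multiplies the tensor by $|c|^{p-2}$. Orthogonal changes of coordinates in $\R^n$ and $\R^N$ take laminates to laminates and transform the tensors accordingly.

Let $G$ be the group of isometries of $\R^{N\times n}$ generated by $O(N-2)$ acting on the last $N-2$ rows, $O(n-2)$ acting on the last $n-2$ columns, and the simultaneous change of sign of the second row and the second column. Its fixed points are the matrices
\[
\diag(x,y)\coloneqq x\,e_1\otimes e_1+y\,e_2\otimes e_2 .
\]
A laminate is \emph{symmetric} if its tensor is $G$-invariant. We write $q_\lam(x,y)\coloneqq\TT(\lam)[\diag(x,y)]$.

Diagonal leaves are symmetric. Joining two symmetric laminates with $\nu=e_1$ or $\nu=e_2$ gives a symmetric laminate. In that case, if $\eta$ is diagonal, the unique minimizer $y\otimes\nu$ in \eqref{lamination} is fixed by $G$, so it is diagonal too.

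\begin{lemma}\label{lem.laminate}
There are symmetric laminates $\lam_\tau$, $0<\tau<1/2$, with root $0$, such that
\[
\lim_{\tau\to0}\tau^{-1}q_{\lam_\tau}(\tau x,y)=q_0(x,y)\coloneqq2^{\frac p2-2}p\,(x^2+2\kappa xy+y^2)\qquad\text{for all }x,y\in\R .
\]
\end{lemma}
\begin{proof}
Let $\sigma$ be the sign of $p-2$ and let $a=-\sigma\tau/(1-\tau)$. By \eqref{dA}, $q_0$ is the form of the leaf $\diag(\sigma,1)$.

\textit{Step 1: A stiff and a soft laminate.} We construct two symmetric laminates with roots $\diag(a,0)$ and $\diag(a,2)$ such that one is stiff and the other is soft. By this we mean that their forms satisfy, respectively,
\[
q_{\rm stiff}(x,y)\ge\tau^{-2}(x^2+y^2),\qquad q_{\rm soft}(x,y)\le o(\tau)(x^2+y^2)\quad\text{as }\tau\to0 .
\]
Below, $M$ is large depending on $\tau$. Joining the leaves $\diag(a,2\pm M)$ with equal weights gives the root $\diag(a,2)$ and a tensor comparable to $M^{p-2}I$. This laminate is stiff if $p>2$ and soft if $p<2$. For the root $\diag(a,0)$ there are three cases.

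If $p<2$, join $\diag(Ma,0)$ and $\diag(a/M,0)$ with weights $1/(M+1)$ and $M/(M+1)$. By \eqref{reuss}, $\lambda_{\min}^{-1}\le c(M^{1-p}+M^{p-2})$, so the result is stiff.

If $p>3$, the leaf $\diag(a,0)$ is soft, because $|a|^{p-2}=o(\tau)$.

If $2<p\le3$, let $\nu^\pm=e_1\pm Me_2$ and $\xi^\pm=a\,e_1\otimes\nu^\pm$. For each sign, join the leaves $\eps\xi^\pm$ and $(2-\eps)\xi^\pm$ with equal weights, where $0<\eps<1$. Then join the two results with equal weights, the normal now being $e_2$. The root is $\diag(a,0)$. Each element of $G$ fixes or exchanges the two branches, so the laminate is symmetric. To estimate its form at $\eta=\diag(x,y)$, we use in the two branches the competitors
\[
\eta\pm Mx\,e_1\otimes e_2=\Big(xe_1\pm\frac yMe_2\Big)\otimes\nu^\pm\mp\frac yM\,e_2\otimes e_1 .
\]
Within each branch, \eqref{lamination} allows us to remove the first summand at the leaf $(2-\eps)\xi^\pm$ and to double it at the leaf $\eps\xi^\pm$. The form is therefore at most
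\[
cM^{p-4}y^2+c(M)\eps^{p-2}(x^2+y^2).
\]
Taking $M$ large and then $\eps$ small makes this laminate soft.

\textit{Step 2: Conclusion.} Join the stiff and the soft laminate with equal weights. The root is $\diag(a,1)$, and the form
\[
q_1(x,y)=\tfrac12\min_{s\in\R}\big\{q_{\rm stiff}(x,y-s)+q_{\rm soft}(x,y+s)\big\}
\]
satisfies $q_1(x,y)\ge x^2/(2\tau^2)$ and $q_1(0,y)\le o(\tau)y^2$. Next, join the leaf $\diag(\sigma,1)$ to this laminate with weights $\tau$ and $1-\tau$. The result $\lam$ has root $\diag(0,1)$, and
\[
\tau^{-1}q_\lam(\tau x,y)=\min_{s\in\R}\Big\{q_0(x-s,y)+\frac{1-\tau}{\tau}\,q_1\Big(\frac{\tau s}{1-\tau},y\Big)\Big\}.
\]
The choice $s=0$ bounds this above by $q_0(x,y)+o(1)y^2$. It is bounded below by $\min_s\{q_0(x-s,y)+s^2/(2\tau)\}$. Hence it tends to $q_0(x,y)$.

Finally, $-\lam$ has root $\diag(0,-1)$ and the same tensor as $\lam$. Joining $\lam$ and $-\lam$ with equal weights moves the root to $0$ and leaves the tensor unchanged.
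\end{proof}

\subsection{A model system}\label{sec.model}
\begin{lemma}\label{lem.model}
There is $\BB_*\in\mathcal M$ with property {\rm(S)} which, outside a closed null set, is continuous and takes its values among the tensors of laminates with root $0$.
\end{lemma}
\begin{proof}
Let $K$ be a large integer, $\tau=\beta\kappa/(2K)$ and $\TT=\TT(\lam_\tau)$. Consider the space of matrices whose only possibly nonzero entries are $\eta_{11}$, $\eta_{22}$ and $\eta_{1i}$, $i\ge3$. By $G$-invariance, $\TT$ maps this space into itself, and on it
\[
\TT[\eta]=b_1\eta_{11}^2+2b_0\eta_{11}\eta_{22}+b_2\eta_{22}^2+b_3\sum_{i\ge3}\eta_{1i}^2,
\]
with $b_1,b_2,b_3>0$ and $b_0^2<b_1b_2$. Lemma~\ref{lem.laminate} says that $(\tau b_1,b_0,b_2/\tau)$ tends to a positive multiple of $(1,\kappa,1)$ as $K\to\infty$. Put
\[
V(t)\coloneqq\frac1{b_1}\Big(\frac{K^2b_2}{t^2}-\frac{\beta Kb_0}{t}\Big),\qquad0<t\le1 .
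\]
Then $V(1)\to-\beta^2\kappa^2/4$. By \eqref{beta}, we can fix $K$, and then $t_1\in(1/2,1)$, such that $V<\gamma(\gamma-\beta)$ on $[t_1,1]$. Completing the square also gives
\begin{equation}\label{Vlower}
V\ge-\frac{\beta^2b_0^2}{4b_1b_2}>-\frac{\beta^2}4 .
\end{equation}

Write $x=r\omega$ with $\omega\in S^{n-1}$ and $(\omega_1,\omega_2)=t(\cos\theta,\sin\theta)$. Let $\varrho(\omega)=1$ for $t>t_1$ and $\varrho(\omega)=\eps>0$ otherwise. Consider
\[
\Lambda\coloneqq\inf\frac{\int_{S^{n-1}}\varrho\,\big(b_3b_1^{-1}|\nabla\phi|^2+V(t)\phi^2\big)\,d\omega}{\int_{S^{n-1}}\varrho\,\phi^2\,d\omega},
\]
where the infimum runs over nonzero $\phi\in W^{1,2}(S^{n-1})$, independent of $\theta$, with $\phi/t\in L^2$. (If $n=2$, then $t\equiv1$ and $\phi$ is constant.) The trial function $\min\{1,2t\}$ shows that $\Lambda<\gamma(\gamma-\beta)$ for small $\eps$, which we now fix. By \eqref{Vlower}, $\Lambda>-\beta^2/4$. Hence
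\[
\Lambda=z(z-\beta)\qquad\text{for some }z\in(\beta/2,\gamma).
\]
By Rellich's theorem the infimum is attained at some $\phi$, and
\begin{equation}\label{sphere}
-\dv_{S^{n-1}}(\varrho\,b_3\nabla\phi)+\varrho\,b_1V\phi=z(z-\beta)\varrho\,b_1\phi\qquad\text{weakly in }\{t>0\}.
\end{equation}

At points with $t>0$, take an orthonormal frame of $\R^n$ beginning with $E_1=\omega$ and $E_2=(-\sin\theta,\cos\theta,0,\dots,0)$. Take an orthonormal frame of $\R^N$ beginning with
\[
F_1=(\cos K\theta,\sin K\theta,0,\dots,0),\qquad F_2=(-\sin K\theta,\cos K\theta,0,\dots,0).
\]
Let $\BB_*(x)$ be the tensor represented by $\varrho\,r^{\beta+2-n}\,\TT$ in these frames. By $G$-invariance, it does not depend on how the frames are completed. Thus $\BB_*\in\mathcal M$, and $\BB_*$ is continuous where $t\notin\{0,t_1\}$. Since $p\ne2$, each $\BB_*(x)$ is the tensor of a rotated and dilated copy of $\lam_\tau$.

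Let $w=r^{-z}\phi F_1$. This map belongs to $W^{1,2}_{\rm loc}(\R^n\setminus\{0\})$, because $\phi/t\in L^2$. We compute
\begin{align*}
Dw&=r^{-z-1}\Big\{F_1\otimes(-z\phi E_1+\nabla\phi)+\frac Kt\phi\,F_2\otimes E_2\Big\},\\
\BB_*Dw&=\varrho\,r^{\beta-z+1-n}\Big\{F_1\otimes\Big[\Big(\frac{Kb_0}t-zb_1\Big)\phi E_1+b_3\nabla\phi\Big]+\Big(\frac{Kb_2}t-zb_0\Big)\phi\,F_2\otimes E_2\Big\}.
\end{align*}
Using $\partial_{E_2}F_2=-KF_1/(rt)$ and \eqref{sphere}, we obtain in $\{t>0\}$
\[
\dv(\BB_*Dw)=r^{\beta-z-n}\Big\{z(z-\beta)\varrho\,b_1\phi+\dv_{S^{n-1}}(\varrho\,b_3\nabla\phi)-\varrho\,b_1V\phi\Big\}F_1=0 .
\]
The set $\{t=0\}$ has codimension two, hence zero $2$-capacity, so the system holds in all of $\R^n\setminus\{0\}$. Therefore $z$ is an exponent of $\BB_*$.
\end{proof}

\section{Linearization}\label{sec.lin}
\subsection{Coefficients generated by a gradient}
\begin{lemma}\label{lem.realize}
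Let $\lam$ be a laminate with root $\xi_0$, let $U$ be bounded and open, and let $g\in C(\overline U;\R^{N\times n})$. Suppose that $|g(x)+\xi|\ge2\eps>0$ for all $x\in\overline U$ and $\xi\in\Sigma(\lam)$. Then $x\mapsto\TT(g(x)+\lam)$ is an $H$-limit on $U$ of fields
\begin{equation}\label{fields}
\partial A(g+\xi_0+D\chi),\qquad\chi\in C_c^\infty(U;\R^N),\qquad\dist\big(\xi_0+D\chi,\Sigma(\lam)\big)\le\eps .
\end{equation}
\end{lemma}
\begin{proof}
The fields \eqref{fields} have common bounds, and \eqref{lamination} preserves these bounds. We argue by induction on the number of leaves. For a leaf, take $\chi=0$. Now let $\lam$ be obtained by joining $\lam_1$ and $\lam_2$ with weights $\tau$ and $1-\tau$, where $\xi_1-\xi_2=a\otimes\nu$.

Let $h$ be a continuous $1$-periodic function with slope $1-\tau$ on $(0,\tau)$ and slope $-\tau$ on $(\tau,1)$. Let $h_j$ be its mollification at scale $1/j$. Choose $\zeta_j\in C_c^\infty(U;[0,1])$ with $|D\zeta_j|\le\sqrt j$ such that, on each compact subset of $U$, $\zeta_j=1$ for large $j$. Set
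\[
\chi_j(x)=j^{-1}\zeta_j(x)h_j(jx\cdot\nu)\,a .
\]
For large $j$, $\xi_0+D\chi_j$ stays within distance $\eps$ of $[\xi_1,\xi_2]$. For $i=1,2$, it equals $\xi_i$ on a finite union $U_{j,i}\subset U$ of open cubes contained in the $i$-th family of slabs in (H5). These sets can be chosen so that $|U\setminus(U_{j,1}\cup U_{j,2})|\to0$.

Let $\BB_j$ equal $\TT(g+\lam_i)$ on $U_{j,i}$ and $\partial A(g+\xi_0+D\chi_j)$ elsewhere. By the induction hypothesis on $U_{j,1}$ and $U_{j,2}$, and by (H3), each $\BB_j$ is an $H$-limit of fields \eqref{fields}. By (H4) and (H5), $\BB_j$ $H$-converges to $\TT(g+\lam)$. The metrizability in (H1) completes the proof.
\end{proof}

\begin{lemma}\label{lem.background}
There is $u\in C^\infty(\R^n\setminus\{0\};\R^N)$ such that $u(2x)=2^{-\gamma}u(x)$, $Du\ne0$ everywhere, and $\partial A(Du)$ has property {\rm(S)}. Moreover, $u=\delta|x|^{-\gamma}e_1$ near $\partial B_1$ for some $\delta>0$.
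\end{lemma}
\begin{proof}
We modify the field $\BB_*$ of Lemma~\ref{lem.model} on $\ann$ four times. At each stage the previous field is held fixed, and it is the $H$-limit of the new fields, whose common bounds may depend on the earlier choices. Thus Lemma~\ref{lem.stable}(ii) lets us retain property (S) at every stage.

First, we sample $\BB_*$ on finer and finer grids. By (H4), we obtain a field with property (S) that equals $\TT(\lam^i)$ on $U_i$. Here the $U_i$ are finitely many disjoint open sets covering $\ann$ up to a null set, and each $\lam^i$ has root $0$.

Second, let $u_0=\delta|x|^{-\gamma}e_1$. As $\delta\to0$, $\TT(Du_0+\lam^i)\to\TT(\lam^i)$ uniformly on $U_i$. We fix $\delta>0$ so that the field equal to $\TT(Du_0+\lam^i)$ on each $U_i$ has property (S).

Third, $x\mapsto Du_0(x)$ is an immersion, and $\Sigma(\lam^i)$ is a finite union of segments. Since $n\ge2$, the relatively closed set $Z_i=\{x\in U_i:-Du_0(x)\in\Sigma(\lam^i)\}$ is null. Choose finite unions of open cubes $V_i\Subset U_i\setminus Z_i$, and replace the field by $\partial A(Du_0)$ outside $\bigcup V_i$. By (H4), property (S) persists if $|\ann\setminus\bigcup V_i|$ is small enough.

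Fourth, we apply Lemma~\ref{lem.realize} on each $V_i$ with $g=Du_0$. Together with (H3), this gives $\chi\in C_c^\infty(\ann;\R^N)$ such that $Du_0+D\chi\ne0$ and $\partial A(Du_0+D\chi)$ has property (S). Extending $u=u_0+\chi$ by the rule $u(2x)=2^{-\gamma}u(x)$ finishes the proof.
\end{proof}

\subsection{The linearized Dirichlet problem}
From now on $\partial\Omega$ is smooth. After a translation and a dilation, we may assume $\overline B_2\subset\Omega$. With $u$ from Lemma~\ref{lem.background}, we choose $\tilde u\in C^\infty(\overline\Omega\setminus\{0\};\R^N)$ such that
\begin{equation}\label{extension}
\tilde u=u\ \text{ in }\overline B_2\setminus\{0\},\qquad\tilde u=0\ \text{ on }\partial\Omega,\qquad D\tilde u\ne0\ \text{ in }\overline\Omega\setminus\{0\}.
\end{equation}
To do so, start with any smooth extension $v$ equal to $\dist(x,\partial\Omega)e_1$ near $\partial\Omega$. Take $\psi\in C_c^\infty(\Omega\setminus\overline B_2)$ equal to one near the compact set $\{Dv=0\}$. The range of $Dv$ is a null set, because $n<nN$. Hence $\tilde u=v+\psi(x)\xi x$ satisfies \eqref{extension} for a small matrix $\xi$ with $-\xi$ outside that range.

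Let $Lw\coloneqq-\dv(\partial A(D\tilde u)Dw)$. For $s\in\R$, let $C^k_s$ be the Banach space of maps $w\in C^k(\overline\Omega\setminus\{0\};\R^N)$ with finite norm
\[
\|w\|_{C^{k,1/2}(\overline\Omega\setminus B_1)}+\sup_{j\ge1}2^{-js}\|w(2^{-j}\cdot)\|_{C^{k,1/2}(\overline\ann)} .
\]
Let $z_0$ be an exponent of $\partial A(Du)$ with $\beta/2<\re z_0<\gamma$. By Lemma~\ref{lem.stable}(i), we can fix $s\in(\re z_0,\gamma)$ and $\eps>0$ such that there is no exponent with $|\re z-s|\le\eps$. Set
\[
X\coloneqq\{w\in C^2_s:w=0\text{ on }\partial\Omega\},\qquad Y\coloneqq C^0_{s+n-\beta}.
\]

\begin{lemma}\label{lem.fredholm}
The operator $L:X\to Y$ has a bounded right inverse $R$ and a nontrivial kernel.
\end{lemma}
\begin{proof}
We may work with complex-valued maps and take real or imaginary parts at the end. We use the Schauder estimates for linear elliptic systems \cite{Gi}. By self-similarity, they hold with uniform constants on the rescaled dyadic annuli.

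\textit{Step 1: Data supported away from the origin.} Since $\beta>0$, Hardy's inequality gives
\[
\int_\Omega|x|^{\beta-n}|v|^2\,dx\le\frac4{\beta^2}\int_\Omega|x|^{\beta+2-n}|Dv|^2\,dx\le c\int_\Omega\partial A(D\tilde u)[Dv]\,dx
\]
for real $v\in C_c^\infty(\Omega\setminus\{0\})$. Let $g\in Y$ vanish in $B_{1/2}$. The Lax--Milgram lemma, in the completion of these test functions, gives a solution $Sg$ of $L(Sg)=g$ that vanishes on $\partial\Omega$ and satisfies $\int_\Omega|x|^{\beta-n}|Sg|^2\,dx\le c\|g\|_Y^2$. The Schauder estimates then give
\begin{equation}\label{S}
\|Sg\|_{X}\le\|Sg\|_{C^2_{\beta/2}}\le c\|g\|_Y .
\end{equation}

\textit{Step 2: The self-similar operator.} Let $L_0=-\dv(\partial A(Du)D\,\cdot\,)$ on $\R^n\setminus\{0\}$, and let $P(z)$ be the associated family. For $g\in C^{0,1/2}$ supported in $\{1/2\le|x|\le2\}$, put
\[
\hat g_z(x)=\sum_{l\in\mathbb Z}|2^lx|^{n-\beta+z}g(2^lx)\in H^0,\qquad W_z=|x|^{-z}P(z)^{-1}\hat g_z\qquad(|\re z-s|\le\eps).
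\]
By \eqref{unfold}, $W_z$ is the unique solution of
\[
L_0W_z=\sum_{l\in\mathbb Z}2^{l(n-\beta+z)}g(2^l\cdot),\qquad W_z(2x)=2^{-z}W_z(x).
\]
Hence $W_z$ is holomorphic in $z$ and has period $2\pi i/\log2$. Let $w$ be its average over a vertical segment of one period. Then $L_0w=g$, and by Cauchy's theorem $w$ does not depend on the segment. Taking $\re z=s\pm\eps$ and applying the Schauder estimates, we find
\[
2^{-js}\|w(2^{-j}\cdot)\|_{C^{2,1/2}(\overline\ann)}\le c\,2^{-\eps|j|}\|g\|_{C^{0,1/2}}\qquad\text{for all }j\in\mathbb Z .
\]

Now let $g\in Y$ vanish outside $B_1$. A dyadic partition of unity gives $g=\sum_{l\ge0}2^{l(s+n-\beta)}g_l(2^l\cdot)$, where the $g_l$ are supported as above and $\|g_l\|_{C^{0,1/2}}\le c\|g\|_Y$. Let $w_l$ be the corresponding solutions. Since $\sum_l2^{-\eps|j-l|}\le c$, the series
\[
R_0g\coloneqq\sum_{l\ge0}2^{ls}w_l(2^l\cdot)
\]
converges locally in $C^{2,1/2}$. It satisfies $L_0R_0g=g$ and $\|R_0g\|_{C^2_s}\le c\|g\|_Y$.

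\textit{Step 3: Conclusion.} Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{1/2}$. For $g\in Y$, let $v=\zeta R_0(\zeta g)$. Then $g-Lv$ vanishes in $B_{1/2}$, and $Rg\coloneqq v+S(g-Lv)$ defines a bounded right inverse.

Finally, let $w_0\neq0$ solve \eqref{floquet} with $\BB=\partial A(Du)$ and $z=z_0$. Then $\zeta w_0\in X$, and $\zeta w_0-S(L(\zeta w_0))$ lies in the kernel of $L$. This map is nonzero by \eqref{S}, because $\re z_0>\beta/2$ implies $\zeta w_0\notin C^2_{\beta/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm.non} and Theorem~\ref{thm.uni}}\label{sec.proof}
\subsection{Proof of Theorem~\ref{thm.non}}
We take $x_0=0$ and $\mu\coloneqq-\dv A(D\tilde u)$, computed pointwise in $\overline\Omega\setminus\{0\}$. By \eqref{extension}, $\mu$ is smooth there. By self-similarity and \eqref{gamma},
\begin{equation}\label{size}
|\mu(x)|\le c|x|^{-\alpha},\qquad\alpha\coloneqq(p-1)\gamma+p=\gamma+n-\beta<\frac nm .
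\end{equation}
Thus $\mu\in L^m$.

\textit{Step 1: A curve of solutions.} Let
\[
\mathcal F(w)\coloneqq-\dv\big(A(D\tilde u+Dw)-A(D\tilde u)\big).
\]
Since $D\tilde u\ne0$, this formula defines a smooth map from a neighborhood of zero in $C^{2,1/2}$ into $C^{0,1/2}$, both on $\overline\Omega\setminus B_1$ and on $\overline\ann$. For $w\in X$ and $j\ge1$, put $w_j=2^{-js}w(2^{-j}\cdot)$ and $\eps_j=2^{-j(\gamma-s)}\le1$. The homogeneity of $A$ gives
\[
2^{-j(s+n-\beta)}\mathcal F(w)(2^{-j}\cdot)=\eps_j^{-1}\mathcal F(\eps_jw_j)\qquad\text{on }\overline\ann .
\]
The maps $v\mapsto\eps_j^{-1}\mathcal F(\eps_jv)$ vanish at zero. Their first and second derivatives are bounded, uniformly in $j$, on a fixed neighborhood of zero. Hence $\mathcal F$ is a $C^1$ map from a neighborhood of zero in $X$ into $Y$, with $\mathcal F(0)=0$ and $\mathcal F'(0)=L$.

By Lemma~\ref{lem.fredholm}, there is $w_*\ne0$ in the kernel of $L$. The derivative of $(t,g)\mapsto\mathcal F(tw_*+Rg)$ with respect to $g$ at $(0,0)$ is the identity of $Y$. The implicit function theorem gives a $C^1$ curve $g(t)$, $|t|<t_0$, with $g(0)=0$, such that
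\[
w^t\coloneqq tw_*+Rg(t)\qquad\text{satisfies}\qquad\mathcal F(w^t)=0 .
\]
The maps $w^t$ are pairwise distinct, since $w^t-RLw^t=tw_*$. Put $u^t\coloneqq\tilde u+w^t$. Then
\[
-\dv A(Du^t)=\mu\ \text{ in }\Omega\setminus\{0\},\qquad u^t=0\ \text{ on }\partial\Omega .
\]
Because $s<\gamma$, we may decrease $t_0$ so that $|Du^t|$ is comparable to $|x|^{-\gamma-1}$. Schauder theory then shows that $u^t$ is smooth in $\overline\Omega\setminus\{0\}$.

\textit{Step 2: Each $u^t$ is a SOLA.} Let $\bar u=u$ outside $B_1$, and
\[
\bar u(x)=\delta\Big(1+\frac\gamma{p'}\big(1-|x|^{p'}\big)\Big)e_1\qquad\text{in }B_1 .
\]
By the last assertion of Lemma~\ref{lem.background}, $\bar u\in C^1(\R^n)$. The field $A(D\bar u)$ is linear in $x$ on $B_1$, so it is locally Lipschitz on $\R^n$. Fix a smooth function $\zeta$ with $\zeta=0$ on $B_1$ and $\zeta=1$ outside $B_2$. For $k\ge2$, define $u_k=u^t$ outside $B_1$, and
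\[
u_k(x)=2^{k\gamma}\bar u(2^kx)+\zeta(2^kx)w^t(x)\qquad\text{in }B_1 .
\]
Then $u_k\in C^1(\overline\Omega)$ vanishes on $\partial\Omega$ and equals $u^t$ outside $B_{2^{1-k}}$.

The rescaled map $2^{-k\gamma}u_k(2^{-k}\cdot)$ equals $\bar u$ in $B_1$. It tends to $u$ in $C^2(\overline\ann)$, again because $s<\gamma$. So, for large $k$, $A(Du_k)$ is Lipschitz, and $u_k$ is the weak solution with the bounded datum $\mu_k\coloneqq-\dv A(Du_k)$. We have $\mu_k=\mu$ outside $B_{2^{1-k}}$, and
\[
|\mu_k|\le c|x|^{-\alpha},\qquad|A(Du_k)|\le c|x|^{1-\alpha}\qquad\text{in }\Omega,
\]
with $c$ independent of $k$. By \eqref{size} and dominated convergence, $\mu_k\to\mu$ in $L^m$ and $A(Du_k)\to A(Du^t)$ in $L^{nm/(n-m)}$.

Finally, $T_\ell(u_k)$ is bounded in $W^{1,p}_0$ by Section~\ref{sec.comp}, so $T_\ell(u^t)\in W^{1,p}_0$ for every $\ell$. Hence $u^t$ is a SOLA. \qed

\subsection{Proof of Theorem~\ref{thm.uni}}
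Here $\Omega$ is again an arbitrary bounded domain. Let $\mu_k\to\mu$ be as in the statement. Write $w=u_j-u_k$ and $\Omega_\ell=\{|u_j|+|u_k|<\ell\}$.

Fix $\ell_0>0$. On $\Omega_{\ell_0}$ the weight $(1+|w|)^{\vartheta-2}$ is bounded below. We apply Lemma~\ref{lem.comp} with $\ell\ge\ell_0$, let $j,k\to\infty$, and then let $\ell\to\infty$. Lemma~\ref{lem.tail} gives
\[
\lim_{j,k\to\infty}\int_{\Omega_{\ell_0}}(A(Du_j)-A(Du_k)):Dw\,dx=0 .
\]
We now use \eqref{mono}, together with H\"older's inequality and $E_k(\ell_0)\le c\ell_0$ if $p<2$, to get
\begin{equation}\label{cauchy}
\lim_{j,k\to\infty}\int_{\Omega_{\ell_0}}|Dw|^p\,dx=0\qquad\text{for every }\ell_0>0 .
\end{equation}
By \eqref{marcin}, $|\Omega\setminus\Omega_{\ell_0}|\to0$ as $\ell_0\to\infty$, uniformly in $j$ and $k$. Hence $\{Du_k\}$ is Cauchy in measure.

Next, let $h$ be as in \eqref{cutoff}. Poincar\'e's inequality for $h\min\{|w|,1\}$ gives
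\[
\int_{\Omega_\ell}\min\{|w|,1\}^p\,dx\le c\int_{\Omega_{2\ell}}|Dw|^p\,dx+c\ell^{1-p}.
\]
By \eqref{cauchy}, $\{u_k\}$ is Cauchy in measure as well. Let $u$ be its limit. Then $T_\ell(u_k)\rightharpoonup T_\ell(u)$ in $W^{1,p}_0$ for every $\ell$, which identifies the limit of $Du_k$ as $Du$. Thus $u$ is a SOLA.

Two approximating sequences for $\mu$ can be interlaced into a single one, to which the above argument applies. Their limits therefore coincide, and the SOLA is unique. \qed

\end{document}
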